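\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{\sc Remarks}

\newcommand\bG{{\mathbb G}}
\newcommand\bL{{\mathbb L}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cO{{\mathcal O}}
\newcommand\id{{\rm id}}
\newcommand\Aut{{\rm Aut}}
\newcommand\Bir{{\rm Bir}}
\newcommand\Hom{{\rm Hom}}
\newcommand\Pic{{\rm Pic}}
\newcommand\dto{\dashrightarrow}

\title{On unique factorization and cancellation\\ for products of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that non-uniruled varieties up to birational equivalence, and
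complete varieties up to isomorphism, factor uniquely into primes under
direct product, once abelian varieties are regarded as units. The
characteristic is arbitrary. In both settings,
$X \times Z \simeq Y \times Z$ implies $X \times A \simeq Y \times A$,
where $A$ is the largest abelian variety acting faithfully on $Z$.
Moreover, a non-uniruled variety $Z$ can be cancelled from all birational
equivalences if and only if $A = 0$.
\end{abstract}

\section{Introduction}

The starting point of this work is the formula
$\Aut^o(X \times Y) = \Aut^o(X) \times \Aut^o(Y)$ for complete varieties,
which Brion deduced from his version of Blanchard's theorem
(see \cite[Corollary 2.3]{Br}). As he observes, it fails for the full
automorphism groups. To understand that failure, one has to compare two
arbitrary product decompositions of the same variety. This leads to two
classical problems. Is the decomposition into indecomposable factors
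unique? Does $X \times Z \cong Y \times Z$ imply $X \cong Y$?

Both answers are negative for abelian varieties, by examples of Shioda
\cite{Sh}; Parigi \cite{Pa} found further examples among fiber bundles
over tori. Fujita \cite{Fu} proved cancellation under a hypothesis on
Albanese varieties. The closest earlier work is that of Horst
\cite{Ho1,Ho2} on compact complex spaces. She showed that cancellation
and uniqueness can only fail in the presence of actions of complex tori,
and obtained uniqueness up to suitable finite coverings. A local
counterpart is due to Hauser and M\"uller \cite{HM}.

The same questions make sense for function fields, where they generalize
a problem of Zariski. Projective spaces cannot be cancelled, since there
are stably rational varieties that are not rational (see \cite{BCSS}).
Positive results have been obtained under assumptions such as general
type (see \cite{Fu,Ka}).

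We solve both problems for non-uniruled varieties up to birational
equivalence, and for complete varieties up to isomorphism, in any
characteristic. In each setting, write $\simeq$ for the equivalence, and
$A_X$ for the largest abelian variety that acts faithfully on $X$
(birationally, in the first setting). Every $X$ which is not an abelian
variety has a factorization
$$
X \times A_X^{\,r-1} \simeq P_1 \times \cdots \times P_r
$$
into prime varieties, which are unique up to order and up to products
with abelian varieties (Theorem \ref{thm:ufd}). No finite coverings are
needed. Furthermore,
$$
X \times Z \simeq Y \times Z \quad \Longrightarrow \quad
X \times A_Z \simeq Y \times A_Z
$$
(Theorem \ref{thm:cancel}). To our knowledge, both statements are new
in both settings, even over the complex numbers. For complete complex
varieties, the special cases where no abelian variety acts should be
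credited to Horst.

Section 2 contains the geometric input: every deformation of the
identity map of $X$ is a family of translations by $A_X$. The birational
statement (Theorem \ref{thm:rig}) is closely related to Hanamura's
description of birational automorphism groups in characteristic $0$
(see \cite{Ha}). Our proof uses neither resolution of singularities nor
minimal models.

In Section 3, we divide $X$ by $A_X$ in a category of functors,
without sheafifying. Any two product decompositions of this quotient have
a common refinement (Proposition \ref{prop:refine}), and all its direct
factors come from varieties (Proposition \ref{prop:split}). As in
universal algebra (see \cite{CJT}), we encode a decomposition by a binary
operation.

The two main theorems are derived in Section 4. We also determine the
full automorphism group of a product when no abelian variety acts
(Corollary \ref{cor:aut}), and prove a finiteness result for direct
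factors (Corollary \ref{cor:finite}).

Section 5 characterizes the non-uniruled varieties that can be cancelled
birationally against arbitrary, possibly uniruled, varieties
(Theorem \ref{thm:crit}), with an application to the Grothendieck ring
(Corollary \ref{cor:K0}). The birational cancellation of a uniruled
factor is not settled here.

\bigskip

\noindent
{\bf Notation and conventions.}
The ground field $k$ is algebraically closed. Varieties are integral,
separated and of finite type. A variety $X$ is \emph{uniruled} if there
is a dominant rational map $\bP^1 \times Y \dto X$, possibly inseparable,
which is not constant on a general $\bP^1$. A product is non-uniruled if
and only if both factors are. Actions of abelian varieties are written
additively, and ``faithful'' is meant scheme-theoretically. All base
points are denoted by $o$.

We work in two settings. In the \emph{biregular setting}, varieties are
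complete and $\simeq$ means isomorphic. In the \emph{birational setting},
varieties are non-uniruled and $\simeq$ means birational. We say that $X$
is \emph{abelian} if $X \simeq B$ for some abelian variety $B$, possibly
a point.

The following standard facts will be used.

\smallskip

\noindent
(F1) Let $B$ be an abelian variety. Any rational map from a smooth
variety to $B$ is a morphism. If $T,T'$ are both smooth or both complete,
then any morphism $u : T \times T' \to B$ with $u(o,o) = 0$ satisfies
$u(t,t') = u(t,o) + u(o,t')$ (see \cite[II.1]{La} and \cite[\S 4]{Mu}).

\smallskip

\noindent
(F2) A faithful action of an abelian variety on a variety has finite
stabilizers. Indeed, a stabilizer acts faithfully on some infinitesimal
neighborhood of the point, and hence is affine.

\smallskip

\noindent
(F3) Let $f : Y \to V$ be proper and birational, with $Y$ normal and $V$
smooth. Then the exceptional locus of $f$ is a union of divisors, each of
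which is birational to some $\bP^1 \times E$ in such a way that $f$
contracts the curves $\bP^1$ (see \cite[VI.1.2 and VI.1.5]{Ko}).

\section{Deforming the identity map}

Let $X$ be a variety and $(T,o)$ a pointed variety. A \emph{deformation
of the identity} is a morphism $\rho : T \times X \to X$ such that
$\rho(o,x) = x$. We write $\rho_t := \rho(t,-)$.

\begin{proposition}\label{prop:rig}
Let $X$ be a complete variety. There is an abelian variety $A_X$, acting
faithfully on $X$, such that every deformation of the identity over a
complete variety $T$ is of the form $\rho(t,x) = x + u(t)$ for a unique
morphism $u : T \to A_X$.
\end{proposition}

\begin{proof}
Consider the proper morphism $\Phi(t,x) := (t,\rho(t,x))$ from
$V := T \times X$ to itself. If some $\rho_t$ contracted a curve, then
so would $\rho_o$, by the rigidity lemma \cite[\S 4]{Mu}. Thus, $\Phi$ is
finite. It is an isomorphism over $o$, hence over a neighborhood of $o$,
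and so it is birational. The sheaves
$\cO_V \subset \Phi_* \cO_V \subset \Phi^2_* \cO_V \subset \cdots$ lie in
the normalization of $\cO_V$, so this chain is stationary. Since
$\Phi^n_*$ is exact and faithful on coherent sheaves, we get
$\cO_V = \Phi_* \cO_V$. Hence $\Phi$ is an automorphism.

Thus, $\rho$ is given by a morphism from $T$ to the connected algebraic
group $\Aut^o(X)_{\rm red}$ (see \cite{MO}). In that group, a complete
subvariety through the neutral element generates an abelian subvariety.
In particular, there is a largest abelian subvariety, and it has the
required property.
\end{proof}

A \emph{rational deformation of the identity} is a rational map
$\rho : T \times X \dto X$, where $T$ is smooth, which is defined at the
generic point of $\{o\} \times X$ and restricts there to the identity.

\begin{theorem}\label{thm:rig}
Let $X$ be a non-uniruled variety. There is an abelian variety $A_X$,
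acting faithfully on a birational model of $X$, such that every rational
deformation of the identity is of the form $\rho(t,x) = x + u(t)$ for a
unique morphism $u : T \to A_X$.
\end{theorem}

\begin{proof}
We may assume that $X$ is normal and closed in a projective space.
By \cite{dJ}, there is a generically finite surjective morphism
$X' \to X$ with $X'$ smooth and projective.

We first show that \emph{the map $\Phi(t,x) := (t,\rho(t,x))$ is
birational}, by an argument in the style of Matsusaka and Mumford
\cite{MM}. This map is \'etale at the generic point of
$\{o\} \times X$, and hence dominant. Its degree is that of a general
$\rho_t$. So we may replace $T$ with the normalization of a curve through
$o$ and a general point. Let $v$ be the valuation defined by
$\{o\} \times X$ on the function field of the target. Then
$\deg \Phi = \sum_w e_w f_w$, where $w$ runs over the extensions of $v$
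to the source, with ramification indices $e_w$ and residue degrees $f_w$.
Extend such a $w$ to a valuation $w'$ of $k(T \times X')$. Then $w'$ is
divisorial and lies over $o$. Its residue field is finite over $k(X)$,
and hence is not ruled. By (F3), the center of $w'$ on $T \times X'$ is a
divisor, which must be $\{o\} \times X'$. Thus, $w$ is the valuation
defined by $\{o\} \times X$. For this one we have $e_w = f_w = 1$, and so
$\deg \Phi = 1$.

Let $V_\rho$ be the closure, in the Hilbert scheme of $X \times X$, of
the family of graphs of the general $\rho_t$. Next, we show that
\begin{equation}\label{eqn:bound}
\dim V_\rho \leq \dim \Pic^o(X').
\end{equation}
A smooth dense open subset $V^0 \subset V_\rho$ parametrizes graphs of
pairwise distinct birational maps. The resulting map
$V^0 \times X' \dto X$ is given by a linear system without fixed part.
Shrinking $V^0$, we may assume that this system has no fixed part on any
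fiber $X'$. Its line bundle defines a morphism $V^0 \to \Pic(X')$.
If (\ref{eqn:bound}) fails, then some fiber of this morphism contains a
curve; let $C$ be the smooth complete model of that curve. By the seesaw
theorem, the induced map $g : C \times X' \dto X$ is given by a linear
system without fixed part in a line bundle $M \boxtimes L$.

Consider the normalization of the graph of $g$. By (F3), its exceptional
divisors over $C \times X'$ are ruled by curves that are not contracted in
$X$. So none of these divisors dominates $X$. It follows that through a
general point $(c,x')$ there passes a complete curve $F$ which avoids the
base locus and is contracted by $g$. Thus,
$\deg(M|_F) + \deg(L|_F) = 0$. Both terms are non-negative, since $M$ and
$L$ have sections that do not vanish at $c$ and $x'$ respectively.
Moreover, $F$ dominates $C$, since $g(c,-)$ is quasi-finite at $x'$.
Hence $M$ has degree $0$ and is trivial. So all sections of
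$M \boxtimes L$ come from $X'$, and $g$ does not depend on $c$. This
contradiction proves (\ref{eqn:bound}).

Now choose $\rho$ such that $V := V_\rho$ has maximal dimension. Let
$\sigma$ be another rational deformation of the identity, over $S$. The
maps $\sigma_s \rho_t$ form a rational deformation $\sigma\rho$ over
$S \times T$. We claim that $V_{\sigma\rho} = V$. Let $t$ be a geometric
generic point of $T$. Letting $s$ tend to $o$ along a general curve, we
obtain a geometric point $z$ of $V_{\sigma\rho}$ whose subscheme has the
graph of $\rho_t$ as an irreducible component. That graph is therefore
defined over the algebraic closure of the residue field $k(z)$ of
$V_{\sigma\rho}$ at $z$, and
$$
\dim V \leq {\rm tr.deg}_k \, k(z) \leq \dim V_{\sigma\rho} \leq \dim V.
$$
So $z$ is generic in $V_{\sigma\rho}$. Its subscheme is then integral,
and equals the graph of $\rho_t$. This proves the claim.

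Taking $\sigma = \rho$, we see that composition defines an associative
rational map $V \times V \dto V$. The residue field of a Hilbert point is
the smallest field of definition of the corresponding subscheme. Hence,
for independent generic points $g,h$ of $V$, any two of $g$, $h$, $gh$
generate the same field. In other words, we have a birational group law.
By the theorems of Weil \cite{We}, it comes from a connected algebraic
group $G$ birational to $V$, and $G$ acts regularly on a model of $X$.
This action is faithful, since the birational map $G \dto V$ factors
through the quotient by its kernel. As $X$ is not uniruled, $G$ contains
neither $\bG_a$ nor $\bG_m$. So $G$ is an abelian variety by Chevalley's
theorem; we set $A_X := G$.

Finally, let $\sigma$ be arbitrary and fix a general $g \in G$. By the
claim, $u(s) := (\sigma_s g) g^{-1}$ defines a rational map $S \dto G$
such that $\sigma(s,x) = x + u(s)$. It is a morphism by (F1), and is
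unique since the action is faithful.
\end{proof}

From now on, $A_X$ denotes the group of Proposition \ref{prop:rig} in the
biregular setting, and that of Theorem \ref{thm:rig} in the birational
setting. It is characterized by the stated property, and contains every
abelian variety that acts faithfully.

\begin{corollary}\label{cor:prod}
In either setting, $A_{X \times Y} = A_X \times A_Y$, and $A_B = B$ for
any abelian variety $B$. The integer $\delta(X) := \dim X - \dim A_X$ is
non-negative, and vanishes if and only if $X$ is abelian.
\end{corollary}

\begin{proof}
Take a deformation of the identity of $X \times Y$ over $T$, and point
$Y$ at a general point (in the birational setting, shrink $Y$ to make it
smooth). The first component is a deformation of the identity of $X$ over
$T \times Y$, and hence equals $x + u(t,y)$. Since $u(o,y) = 0$, the map
$u$ does not depend on $y$ by (F1). Arguing likewise for the second
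component, we obtain the product formula. The equality $A_B = B$ follows
from (F1) as well.

On a model where $A_X$ acts regularly, all orbits are complete of
dimension $\dim A_X$, by (F2). So $\delta(X) \geq 0$. If equality holds,
then there is a single orbit. Its stabilizer acts trivially, and hence is
zero.
\end{proof}

We will also need a form of the theorem of Nishi and Matsumura
(compare \cite[Corollary 3.5]{Br}); we recall the short proof.

\begin{lemma}\label{lem:nm}
Let an abelian variety $A$ act faithfully on a variety $X$ which is
smooth or projective. Then there exist a morphism $\nu : X \to A$ and an
integer $N \geq 1$ such that $\nu(x + a) = \nu(x) + Na$.
\end{lemma}

\begin{proof}
Fix a point $o \in X$; its orbit map $A \to X$ is finite. There is a line
bundle on $X$ whose pull-back to $A$ is ample. Indeed, we may take an
ample one if $X$ is projective. If $X$ is smooth, we take the divisor
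complementary to an affine neighborhood of $o$; its pull-back has affine
complement, and so is ample. Pulling back this line bundle under the
action, we get an equivariant morphism from $X$ to a component of
$\Pic(A)$. On that component, $A$ acts by translations via an isogeny
$\lambda : A \to \Pic^o(A)$. It remains to compose with an isogeny
$\lambda'$ such that $\lambda' \lambda = N$.
\end{proof}

\section{Refining product decompositions}

We treat both settings at once, by means of a category $\cC$. In the
biregular setting, $\cC$ consists of pointed complete varieties and
pointed morphisms. In the birational setting, its objects are all pointed
smooth varieties, and its morphisms are the rational maps that are
defined at $o$ and send $o$ to $o$. In both cases, $\cC$ has finite
products. Also, idempotents split in $\cC$: the fixed subscheme of an
idempotent endomorphism is a retract, and hence is a complete variety
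(resp.\ is smooth at $o$).

We embed $\cC$ in the category of contravariant functors from $\cC$ to
pointed sets, and compute with elements of such functors. By the above,
any direct factor of a representable functor is representable.

In the biregular setting, we call every object \emph{admissible}. In the
birational setting, an object $X$ is \emph{admissible} if it is not
uniruled and the action $A_X \times X \dto X$ is defined at $(0,o)$; this
holds for a general base point. Products of admissible objects are
admissible. Any equivalence $\simeq$ between two products becomes an
isomorphism between products of admissible objects, for suitable base
points.

\begin{lemma}\label{lem:free}
If $X$ is admissible, then $A_X(T)$ acts freely on $X(T)$ for every
object $T$ of $\cC$.
\end{lemma}

\begin{proof}
Let $f \in X(T)$ and $u \in A_X(T)$ satisfy $f + u = f$. In the biregular
setting, the value of $u$ at a geometric generic point is torsion by
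(F2). In the birational setting, Lemma \ref{lem:nm} yields a rational map
$\nu : X \dto A_X$, which is a morphism by (F1); applying it gives
$Nu = 0$. In both cases $u$ has finite image, so that $u = u(o) = 0$.
\end{proof}

For any admissible $X$, we define a functor $\bar X$ by
$$
\bar X(T) := X(T)/A_X(T).
$$
By Corollary \ref{cor:prod}, this construction commutes with products and
sends abelian varieties to a point.

By Yoneda's lemma, every morphism $\bar f : \bar X \to \bar Y$ lifts to a
morphism $f : X \to Y$, unique up to adding a morphism $X \to A_Y$. We
have $f(x + a) = f(x) + c(x,a)$ for a unique
$c : X \times A_X \to A_Y$, and $c(x,0) = 0$. In view of (F1), this yields
\begin{equation}\label{eqn:equiv}
f(x + a) = f(x) + f_*(a)
\end{equation}
for a homomorphism $f_* : A_X \to A_Y$.

The next result is a version of Schanuel's lemma.

\begin{lemma}\label{lem:schanuel}
Every isomorphism $\bar f : \bar X \to \bar Y$ is induced by an
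isomorphism $X \times A_Y \cong Y \times A_X$.
\end{lemma}

\begin{proof}
Let $f$ be a lift. By Lemma \ref{lem:free}, the map
$(x,b) \mapsto (x, f(x) + b)$ identifies $X \times A_Y$ with the fiber
product $X \times_{\bar Y} Y$. A lift of $\bar f^{-1}$ identifies the
same fiber product with $Y \times A_X$.
\end{proof}

\begin{proposition}\label{prop:split}
Let $X$ be admissible, and let $\bar X = P \times Q$ be a decomposition
of functors. Then there are admissible objects $X_P$, $X_Q$ such that
$$
X \times A_X \cong X_P \times X_Q, \quad A_{X_P} = A_{X_Q} = A_X, \quad
\bar X_P = P, \quad \bar X_Q = Q.
$$
\end{proposition}

\begin{proof}
Set $A := A_X$, and let $X_P, X_Q \subset X$ be the preimages of
$P \times \{o\}$ and $\{o\} \times Q$. Lift the operation
$((p,q),(p',q')) \mapsto (p,q')$ to a morphism $m : X \times X \to X$.
Then $m(x,x) = x + u(x)$ for some $u : X \to A$. Replacing $m(x,y)$ with
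$m(x,y) - u(x)$, we may assume that $m(x,x) = x$. By (\ref{eqn:equiv}),
$$
m(x + a, y + b) = m(x,y) + \alpha(a) + \beta(b)
$$
for endomorphisms $\alpha,\beta$ of $A$, and $\alpha + \beta = \id$.
Now consider
$$
\Psi : X \times A \longrightarrow X_P \times X_Q, \quad
(x,b) \longmapsto \big( m(x,o) + b, \; m(o,x) - b \big).
$$
The group $A \times A$ acts freely on both sides, with quotient
$P \times Q$, and $\Psi$ induces the identity of that quotient. Moreover,
$\Psi$ is equivariant relative to
$(a,b) \mapsto (\alpha(a) + b, \beta(a) - b)$. This is an automorphism of
$A \times A$, because $\alpha + \beta = \id$. So $\Psi$ is an
isomorphism.

It follows that $X_P$ and $X_Q$ are representable, and non-uniruled in
the birational setting. Their $A$-actions give homomorphisms
$A \to A_{X_P}$ and $A \to A_{X_Q}$. By Corollary \ref{cor:prod}, the
product of these homomorphisms is an isomorphism; hence so is each of
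them. This implies the remaining assertions.
\end{proof}

In particular, all direct factors of $\bar X$, and their products, are
again of the form $\bar Y$. These functors are rigid in the following
sense:

\begin{lemma}\label{lem:rigid}
Let $T,X$ be admissible. Any morphism
$\bar\rho : \bar T \times \bar X \to \bar X$ such that
$\bar\rho(o,x) = x$ is the second projection.
\end{lemma}

\begin{proof}
A lift $\rho$ satisfies $\rho(o,x) = x + u(x)$ for some $u : X \to A_X$.
Apply Proposition \ref{prop:rig} or Theorem \ref{thm:rig} to
$\rho(t,x) - u(x)$.
\end{proof}

\begin{proposition}\label{prop:refine}
Let $X$ be admissible, and $\bar X = P \times Q = P' \times Q'$ two
decompositions. Then
$$
P = P_1 \times P_2, \quad Q = Q_1 \times Q_2, \quad
P' = P_1 \times Q_1, \quad Q' = P_2 \times Q_2,
$$
compatibly with the projections from $\bar X$.
\end{proposition}

\begin{proof}
Let $m(v,w)$ be the element of $\bar X$ which has the $P'$-coordinate of
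$v$ and the $Q'$-coordinate of $w$. Then
\begin{equation}\label{eqn:band}
m(v,v) = v, \qquad m(m(u,v),w) = m(u,w) = m(u,m(v,w)).
\end{equation}
For $x \in P$ and $s,t \in Q$, consider the $P$-coordinate of
$m((x,s),(x,t))$. It equals $x$ when $s = t = o$, and hence for all $s,t$
by Lemma \ref{lem:rigid}. Thus,
$$
m\big( (x,s),(x,t) \big) = \big( x, \mu_x(s,t) \big),
$$
where the operations $\mu_x$ satisfy the identities (\ref{eqn:band}).

We claim that $\mu_x$ equals $\mu := \mu_o$. Indeed, the relation
$$
\mu_x \big( \mu(w,s), \mu(t,w) \big) = w
$$
holds for $x = o$ by (\ref{eqn:band}). By Lemma \ref{lem:rigid}, with
parameters $(x,s,t)$, it holds identically. For $w = \mu(s,t)$, it reads
$\mu_x(s,t) = \mu(s,t)$, as claimed.

By (\ref{eqn:band}) again, $\mu$ identifies $Q$ with $Q_1 \times Q_2$,
where $Q_1 := \mu(Q,o)$ and $Q_2 := \mu(o,Q)$; we then have
$\mu((s_1,s_2),(t_1,t_2)) = (s_1,t_2)$. By the definition of $m$, the
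$P'$-coordinate of $(x,s_1,s_2)$ does not depend on $s_2$, and its
$Q'$-coordinate does not depend on $s_1$. Exchanging the roles of $P$ and
$Q$, we get a decomposition $P = P_1 \times P_2$ with the analogous
properties. So the isomorphism $P \times Q \to P' \times Q'$ is the
product of two morphisms $P_1 \times Q_1 \to P'$ and
$P_2 \times Q_2 \to Q'$. Both of them must be isomorphisms.
\end{proof}

\section{Unique factorization and cancellation}

We now forget base points. In either setting, we say that $X$ and $Y$ are
\emph{associated}, and write $X \approx Y$, if
$X \times B \simeq Y \times B'$ for some abelian varieties $B,B'$. Then
$\delta(X) = \delta(Y)$. We say that $X$ is \emph{prime} if it is not
abelian, and if $X \approx X_1 \times X_2$ forces $X_1$ or $X_2$ to be
abelian.

\begin{theorem}\label{thm:ufd}
The following hold for complete varieties up to isomorphism, and for
non-uniruled varieties up to birational equivalence.

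\smallskip\noindent
{\rm (i)} $X \approx Y$ if and only if
$X \times A_Y \simeq Y \times A_X$.

\smallskip\noindent
{\rm (ii)} If $X$ is not abelian, then
$X \times A_X^{\,r-1} \simeq P_1 \times \cdots \times P_r$ for some
primes $P_1, \ldots, P_r$.

\smallskip\noindent
{\rm (iii)} If
$P_1 \times \cdots \times P_r \approx Q_1 \times \cdots \times Q_s$ with
all $P_i$, $Q_j$ prime, then $r = s$, and $P_i \approx Q_i$ after
reordering.

\smallskip\noindent
Thus, the classes of associated varieties form a free commutative monoid.
\end{theorem}

\begin{proof}
(i) If $X \approx Y$, then $\bar X \cong \bar Y$ for suitable base
points, and Lemma \ref{lem:schanuel} applies. The converse is clear.

(ii) We argue by induction on $\delta(X)$. If $X$ is not prime, then
$\bar X \cong \bar X_1 \times \bar X_2$ for suitable base points, where
$\delta(X_1), \delta(X_2) > 0$. By Proposition \ref{prop:split} and Lemma
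\ref{lem:schanuel}, we have $X \times A_X \simeq X'_1 \times X'_2$ with
$X'_i \approx X_i$ and $A_{X'_i} = A_X$. Now apply the induction
hypothesis to $X'_1$ and $X'_2$.

(iii) Suppose that $X_1 \times X_2 \approx Y_1 \times Y_2$. By
Propositions \ref{prop:refine} and \ref{prop:split} together with Lemma
\ref{lem:schanuel}, there are varieties $V_{ij}$ such that
$X_i \approx V_{i1} \times V_{i2}$ and
$Y_j \approx V_{1j} \times V_{2j}$. By induction, the same holds for any
numbers of factors. So $P_i \approx \prod_j V_{ij}$ and
$Q_j \approx \prod_i V_{ij}$ for some array $(V_{ij})$. Each row and each
column has exactly one non-abelian entry, which gives the assertion.
\end{proof}

For instance, $X^n \simeq Y^n$ implies
$X \times A_Y \simeq Y \times A_X$. When $A_X = 0$, the factorization is
canonical, and the product formula for $\Aut^o$ extends to all
automorphisms:

\begin{corollary}\label{cor:aut}
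Assume that $A_X = 0$. Then $X \simeq \prod_i P_i^{n_i}$ for pairwise
inequivalent primes $P_i$, unique up to order and $\simeq$. Moreover,
$$
\Aut(X) \cong \prod_i \Aut(P_i)^{n_i} \rtimes S_{n_i}
$$
in the biregular setting. The same formula holds for $\Bir$ in the
birational setting.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{thm:ufd}. Consider two
decompositions $X = \prod_i X_i = \prod_j X'_j$ into primes, and choose a
general base point; then $\bar X = X$. Apply Proposition
\ref{prop:refine} with $P = X_i$ and $P' = X'_j$. It shows that the
projections to $X_i$ and to $X'_j$ differ by an isomorphism, unless the
former does not depend on the $X'_j$-coordinate. This last case cannot
occur for all $j$. So every automorphism permutes the projections to the
prime factors, which gives the formula.
\end{proof}

To distinguish between associated varieties, we introduce a linear
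invariant. Let $B$ be an abelian variety. By (F1), any morphism
(resp.\ rational map) $u$ from $X$ to $B$ satisfies
$u(x + a) = u(x) + u_*(a)$ for a homomorphism $u_* : A_X \to B$. We set
$$
E_X(B) := \Hom(A_X,B)/\{ u_* \},
$$
and denote by $\xi_X \in E_X(A_X)$ the class of the identity. Then $E_X$
is an additive functor of $B$, which involves no base point. It vanishes
if $X$ is abelian, and $E_{X \times Y} = E_X \oplus E_Y$ by (F1).

Thus, an equivalence $X \times B \simeq Y \times B'$, with $B,B'$
abelian varieties, yields an isomorphism of functors $E_Y \to E_X$.
We call the isomorphisms obtained in this way \emph{geometric}. They are
stable under inverses, compositions and direct sums. Also, by
(\ref{eqn:equiv}), every morphism $\bar f : \bar X \to \bar Y$ yields a
map $E_Y \to E_X$, $\psi \mapsto \psi f_*$, independent of the lift $f$.
If $\bar f$ is an isomorphism, then this map is geometric by Lemma
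\ref{lem:schanuel}. Conversely, every geometric isomorphism comes from
such an $\bar f$, for suitable base points.

\begin{lemma}\label{lem:lift}
Let $\theta : E_Y \to E_X$ be a geometric isomorphism. If
$\theta(\xi_Y) \in E_X(A_Y)$ is the class of an isomorphism
$\varphi : A_X \to A_Y$, then $X \simeq Y$.
\end{lemma}

\begin{proof}
Choose base points and an isomorphism $\bar f : \bar X \to \bar Y$
inducing $\theta$, with a lift $f$. By assumption, $\varphi = f_* + u_*$
for some $u : X \to A_Y$, and we may assume that $u(o) = 0$. Then $f + u$
lifts $\bar f$ and is equivariant relative to $\varphi$. By Lemma
\ref{lem:free}, it is an isomorphism in $\cC$.
\end{proof}

\begin{theorem}\label{thm:cancel}
In either setting, if $X \times Z \simeq Y \times Z$, then
$X \times A_Z \simeq Y \times A_Z$.
\end{theorem}

\begin{proof}
Choose base points, and write the equivalence as an identification
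$W = X \times Z = Y \times Z'$ of admissible objects; here $Z'$ is $Z$
with a possibly different base point. By Propositions \ref{prop:refine}
and \ref{prop:split}, there are compatible decompositions
\begin{equation}\label{eqn:four}
\bar X = \bar V \times \bar U, \quad \bar Z = \bar U' \times \bar S, \quad
\bar Y = \bar V \times \bar U', \quad \bar Z' = \bar U \times \bar S.
\end{equation}
Since $U' \times S \approx Z \approx U \times S$, Theorem \ref{thm:ufd}
gives $U \approx U'$. Fix a geometric isomorphism
$\theta : E_{U'} \to E_U$.

Set $D := A_W = A_X \times A_Z = A_Y \times A_{Z'}$, and write
$$
\xi_W = (\xi, \eta, \eta', \zeta) \in
E_V(D) \oplus E_U(D) \oplus E_{U'}(D) \oplus E_S(D).
$$
Then $(\xi,\eta) \in E_X(D)$ is the class of the inclusion
$A_X \to D$. In other words, $(\xi,\eta) = \xi_{X \times A_Z}$.
Likewise, $(\xi,\eta') = \xi_{Y \times A_{Z'}}$.

Since $(\eta',\zeta)$ is the class of the inclusion $A_Z \to D$, the
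element $\eta'$ comes from $E_{U'}(A_Z)$. Hence
$(0,\theta\eta') \in E_X(D)$ is the class of a homomorphism
$h : A_X \to A_Z \subset D$. The automorphism
$\varphi(a,c) := (a, c + h(a))$ of $D = A_X \times A_Z$ satisfies
$$
\varphi \cdot (\xi,\eta) = (\xi, \eta + \theta\eta').
$$
By symmetry, there is an automorphism $\varphi'$ of $D$ such that
$$
\varphi' \cdot (\xi,\eta') = (\xi, \eta' + \theta^{-1}\eta).
$$
The right-hand sides correspond to each other under the geometric
isomorphism
$\id \oplus \theta : E_{Y \times A_{Z'}} \to E_{X \times A_Z}$. So this
isomorphism sends $\xi_{Y \times A_{Z'}}$ to the class of
$\varphi'^{-1} \varphi$. We conclude by Lemma \ref{lem:lift}.
\end{proof}

\begin{corollary}\label{cor:finite}
A projective variety, or a smooth complete variety, has only finitely
many direct factors up to isomorphism. A non-uniruled variety has only
finitely many birational direct factors up to birational equivalence.
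\end{corollary}

\begin{proof}
Let $X$ be such a variety. The finitely generated group $E_X(B)$ is
killed by the integer $N$ of Lemma \ref{lem:nm}, and hence is finite. By
Theorem \ref{thm:ufd}, the direct factors $Y$ of $X$ fall into finitely
many classes of associated varieties. The groups $A_Y \subset A_X$ fall
into finitely many isomorphism classes, since this holds for the abelian
subvarieties of any abelian variety (see \cite{LOZ}). So we may fix a
factor $Y_0$, and consider only those $Y$ such that $Y \approx Y_0$ and
$A_Y \cong A_{Y_0}$. For each of them, transport $\xi_Y$ to an element of
the finite group $E_{Y_0}(A_{Y_0}) \subset E_X(A_{Y_0})$. This element
determines $Y$, by Lemma \ref{lem:lift}.
\end{proof}

\section{Varieties that can be cancelled}

We first show that every non-zero $A_Z$ does obstruct cancellation.
The construction is of the same kind as those in \cite{Sh,Pa}.

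\begin{proposition}\label{prop:sharp}
Let an abelian variety $A \neq 0$ act faithfully on a variety $Z$ which
is smooth or projective. Then there are smooth projective varieties
$X,Y$, containing no rational curves, such that
$X \times Z \cong Y \times Z$ and $X$ is not birational to $Y$.
\end{proposition}

\begin{proof}
Let $\nu : Z \to A$ and $N$ be as in Lemma \ref{lem:nm}, and
$g := \dim A$. Choose a prime $\ell > 2g + 1$ which is invertible in $k$
and does not divide $N$. Let $f_1, \ldots, f_{2g}$ be polynomials of
degree $\ell$ whose $2g\ell$ roots are distinct and form a set with
trivial stabilizer in $\Aut(\bP^1)$. Adjoining their $\ell$-th roots to
$K := k(\bP^1)$, we obtain a Galois cover $C \to \bP^1$ of genus at least
$2$. We identify its group with $F := A[\ell]$. For
$r \in (\bZ/\ell\bZ)^*$, let
$$
X_r := (A \times C)/F, \qquad s \cdot (a,c) := (a + rs, s \cdot c).
$$
This action is free, so that $X_r$ is smooth, projective, and contains no
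rational curves. We take $X := X_1$ and $Y := X_r$, where $r$ is a
primitive root modulo $\ell$.

To any matrix
$M = \left(\begin{smallmatrix} \alpha & \beta \\ \gamma & \epsilon
\end{smallmatrix}\right) \in {\rm SL}_2(\bZ)$ congruent to the identity
modulo $N$, we assign the endomorphism
$$
(a,z) \longmapsto \Big( \alpha a + \frac{\beta}{N}\, \nu(z), \;
z + \gamma a + \frac{\epsilon - 1}{N}\, \nu(z) \Big)
$$
of $A \times Z$. It is equivariant relative to the automorphism $M$ of
$A \times A$, and its inverse is the endomorphism assigned to $M^{-1}$.
We may choose $M$ congruent to ${\rm diag}(r,r^{-1})$ modulo $\ell$. Then
this automorphism transforms the translation by $(s,0)$ into that by
$(rs,0)$, for all $s \in F$. Taking the product with $C$ and dividing by
$F$, we get $X_1 \times Z \cong X_r \times Z$.

Assume that there is a birational map $X_1 \dto X_r$. By (F3), it is an
isomorphism. Any morphism from an abelian variety to $X_r$ lifts to
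$A \times C$ after an isogeny, and hence has its image in a fiber of
$X_r \to \bP^1$. So our isomorphism descends to an automorphism of
$\bP^1$. The latter preserves the set of multiple fibers, that is, the
set of roots of the $f_i$; thus, it is the identity. Hence the generic
fibers are isomorphic as $A$-torsors over $K$, up to an automorphism
$\varphi$ of $A$.

The classes of these torsors are the images of $\chi$ and $r\chi$ under
the map $H^1(K,F) \to H^1(K,A)$, where $\chi$ is a surjection from the
absolute Galois group of $K$ onto $F$. That map is injective, since
$A(K) = A(k)$ is divisible. So $\varphi$ acts on $F$ as multiplication by
$r$. Taking determinants, we get $r^{2g} \equiv \deg \varphi = 1$ modulo
$\ell$, which contradicts the choice of $r$ and $\ell$.
\end{proof}

Together with Theorem \ref{thm:cancel}, this shows that a projective
variety $Z$ can be cancelled from all isomorphisms of complete varieties
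exactly when $\Aut^o(Z)$ contains no non-zero abelian variety. In the
birational setting, the other factors may even be uniruled:

\begin{theorem}\label{thm:crit}
For a non-uniruled variety $Z$, the following conditions are equivalent.

\smallskip\noindent
{\rm (i)} Whenever $X,Y$ are varieties such that $X \times Z$ and
$Y \times Z$ are birational, $X$ and $Y$ are birational.

\smallskip\noindent
{\rm (ii)} No non-zero abelian variety acts faithfully on a birational
model of $Z$.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) follows from Proposition \ref{prop:sharp}, applied
to the smooth locus of such a model.

(ii)$\Rightarrow$(i). By spreading out and specializing, the hypotheses
and the conclusion are unchanged under extensions of algebraically closed
fields. So we may assume that $k$ is uncountable.

For any variety $X$, the compositum of two non-uniruled subfields of
$k(X)$ is non-uniruled, and so is any finite extension of such a
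subfield. Hence $k(X)$ has a largest non-uniruled subfield $k(R_X)$,
which is algebraically closed in $k(X)$. We claim that
$R := R_{X \times Z}$ is birational to $R_X \times Z$. Indeed, we have
dominant maps $X \times Z \dto R \dto R_X \times Z$. The geometric
generic fiber of $R$ over $Z$ is integral and non-uniruled; hence so is a
very general fiber (see \cite[IV.1.8]{Ko}). That fiber is dominated by
$X$, and so has dimension at most $\dim R_X$. Thus, $k(R)$ is algebraic
over $k(R_X \times Z)$. But the latter field is algebraically closed in
$k(X \times Z)$, since $k(Z)/k$ is a regular extension. This proves the
claim.

Now choose a general base point, and write the given birational map as an
identification $W = X \times Z = Y \times Z'$ in $\cC$. By the claim, it
induces an identification $R_X \times Z = R_Y \times Z'$ of admissible
objects. As $\bar Z = Z$ and $\bar Z' = Z'$, the decompositions
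(\ref{eqn:four}) take the form
$$
\bar R_X = \bar V \times U, \quad Z = U' \times S, \quad
\bar R_Y = \bar V \times U', \quad Z' = U \times S,
$$
where $A_U = A_{U'} = 0$. By Theorem \ref{thm:ufd}, $U$ and $U'$ are
birational. The projection $W \to U$ factors through $X$, and the
projection $W \to U'$ factors through $Y$.

Let $F$ be the fiber of the morphism of functors
$W \to U \times U' \times S$ at the base point. The fiber of
$W \to U' \times S = Z$ is $X$. Computing it from the decomposition
$W = Y \times U \times S$, we find that $X \cong F \times U$. Likewise,
$Y \cong F \times U'$. In particular, $F$ is representable, and $X$ is
birational to $Y$.
\end{proof}

In characteristic $0$, let $K_0({\rm Var}_k)$ be the Grothendieck ring of
varieties, and $\bL$ the class of the affine line. By Larsen and Lunts
\cite{LL}, sending each smooth projective variety to its stable
birational class identifies $K_0({\rm Var}_k)/(\bL)$ with the monoid ring
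of these classes. Poonen \cite{Po} constructed zero-divisors in
$K_0({\rm Var}_k)$ from abelian varieties. We obtain:

\begin{corollary}\label{cor:K0}
Assume that $k$ has characteristic $0$, and consider smooth projective
non-uniruled varieties in the birational setting.

\smallskip\noindent
{\rm (i)} The class of $Z$ is a zero-divisor in $K_0({\rm Var}_k)/(\bL)$
if and only if $A_Z \neq 0$.

\smallskip\noindent
{\rm (ii)} The classes of pairwise non-associated primes are
algebraically independent in $K_0({\rm Var}_k)$.
\end{corollary}

\begin{proof}
If $X$ is not uniruled, then $R_{X \times \bP^n} \simeq X$. So stably
birational non-uniruled varieties are birational. An element of a
commutative monoid is a zero-divisor in the monoid ring exactly when it
cannot be cancelled. Thus, (i) follows from Proposition \ref{prop:sharp}
and Theorem \ref{thm:crit}. By Theorem \ref{thm:ufd}, distinct monomials
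in pairwise non-associated primes are not stably birational; this
gives (ii).
\end{proof}

\begin{remarks}
(i) Some hypothesis on the varieties is needed in Theorem
\ref{thm:cancel}. The biregular statement fails for non-complete
varieties, with $Z$ the affine line, by Danielewski's examples (see
\cite{Du}). The birational statement fails for uniruled varieties, with
$Z = \bP^3$, by \cite{BCSS}.

\smallskip\noindent
(ii) By \cite{BCSS} again, $\bP^1$ cannot be cancelled birationally, and
hence no ruled variety can. So Theorem \ref{thm:crit} leaves open only
the case that $Z$ is uniruled but not ruled. Our proof of Theorem
\ref{thm:rig} does not apply to these varieties, and we do not know which
of them can be cancelled.
\end{remarks}

\begin{thebibliography}{BCSS}

\bibitem[BCSS]{BCSS}
A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and
P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non
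rationnelles}, Ann. of Math. {\bf 121} (1985), 283--318.

\bibitem[Br]{Br}
M.~Brion, \emph{On automorphism groups of fiber bundles},
arXiv preprint, December 2010.

\bibitem[CJT]{CJT}
C.~C.~Chang, B.~J\'onsson and A.~Tarski, \emph{Refinement properties for
relational structures}, Fund. Math. {\bf 55} (1964), 249--281.

\bibitem[dJ]{dJ}
A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES {\bf 83} (1996), 51--93.

\bibitem[Du]{Du}
A.~Dubouloz, \emph{Additive group actions on Danielewski varieties and
the cancellation problem}, arXiv:math/0507505.

\bibitem[Fu]{Fu}
T.~Fujita, \emph{Cancellation problem of complete varieties},
Invent. Math. {\bf 64} (1981), 119--121.

\bibitem[Ha]{Ha}
M.~Hanamura, \emph{Structure of birational automorphism groups, I:
non-uniruled varieties}, Invent. Math. {\bf 93} (1988), 383--403.

\bibitem[HM]{HM}
H.~Hauser and G.~M\"uller, \emph{The cancellation property for direct
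products of analytic space germs}, Math. Ann. {\bf 286} (1990), 209--223.

\bibitem[Ho1]{Ho1}
C.~Horst, \emph{Decomposition of compact complex varieties and the
cancellation problem}, Math. Ann. {\bf 271} (1985), 467--477.

\bibitem[Ho2]{Ho2}
C.~Horst, \emph{On product decompositions of complex spaces},
Habilitationsschrift, M\"unchen.

\bibitem[Ka]{Ka}
M.-C.~Kang, \emph{A note on the birational cancellation problem},
J. Pure Appl. Algebra {\bf 77} (1992), 141--154.

\bibitem[Ko]{Ko}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem[La]{La}
S.~Lang, \emph{Abelian varieties}, Interscience, 1959.

\bibitem[LL]{LL}
M.~Larsen and V.~Lunts, \emph{Motivic measures and stable birational
geometry}, Mosc. Math. J. {\bf 3} (2003), 85--95.

\bibitem[LOZ]{LOZ}
H.~W.~Lenstra, F.~Oort and Yu.~G.~Zarhin, \emph{Abelian subvarieties},
J. Algebra {\bf 180} (1996), 513--516.

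\bibitem[MM]{MM}
T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on
deformations of polarized varieties}, Amer. J. Math. {\bf 86} (1964),
668--684.

\bibitem[MO]{MO}
H.~Matsumura and F.~Oort, \emph{Representability of group functors, and
automorphisms of algebraic schemes}, Invent. Math. {\bf 4} (1967), 1--25.

\bibitem[Mu]{Mu}
D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Pa]{Pa}
G.~Parigi, \emph{Sur la simplification par les tores complexes},
J. Reine Angew. Math. {\bf 322} (1981).

\bibitem[Po]{Po}
B.~Poonen, \emph{The Grothendieck ring of varieties is not a domain},
Math. Res. Lett. {\bf 9} (2002), 493--497.

\bibitem[Sh]{Sh}
T.~Shioda, \emph{Some remarks on abelian varieties},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 24} (1977), 11--21.

\bibitem[We]{We}
A.~Weil, \emph{On algebraic groups of transformations},
Amer. J. Math. {\bf 77} (1955), 355--391.

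\end{thebibliography}

\end{document}
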